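\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cC{{\mathcal C}}
\def\cT{{\mathcal T}}
\def\mm{{\mathbf m}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Sasakian Manifolds with No Extremal Metric]{Simply Connected Sasakian Manifolds with No Extremal Sasaki Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Extremal Sasaki metrics, Massey products, cubic forms, exotic spheres}
\subjclass[2020]{Primary: 53C25; Secondary: 32Q26, 57S15}

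\begin{abstract}
We construct infinitely many closed simply connected Sasakian 7-manifolds that carry no extremal Sasaki metric, and hence none of constant scalar curvature (CSC), whatever the contact structure, CR structure or Reeb vector field. The proof rests on a rigidity theorem: for suitable circle bundles over a projective threefold, the homotopy type forces every Sasakian structure to be regular and determines the cubic form and the polarization of the quotient. We also show that the connected sum of any of our examples with an exotic 7-sphere has no Sasakian structure at all.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Our aim is to show that the topology of a simply connected Sasakian manifold can obstruct the existence of extremal Sasaki metrics. The starting point is the paper \cite{BT14} of Boyer and T{\o}nnesen-Friedman, who asked when a Sasaki cone contains a ray of constant scalar curvature.

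Extremal metrics were introduced by Calabi \cite{Cal82} in K\"ahler geometry and by Boyer, Galicki and Simanca \cite{BGS08} in Sasakian geometry. A Sasaki metric is extremal, or CSC, when its transverse K\"ahler metric is. For a fixed Reeb vector field, existence is tied to stability; see \cite{CS18} and the recent work \cite{JP26}. However, one is also free to move the Reeb field in the Sasaki cone. This produces Sasaki-Einstein metrics in the toric case \cite{FOW09}. It also produces the CSC metrics on $S^3$-bundles over Riemann surfaces in \cite{BT14}, even when the regular ray has no extremal representative.

Moving the Reeb field is not always enough. There are Sasaki cones without CSC rays \cite{GMSY07,BHLT23} and Sasaki cones without extremal rays \cite{BvC18}. These results concern a given Sasaki cone, and a manifold usually has infinitely many unrelated ones. For instance, there are obstructed cones on spheres, and yet every odd dimensional homotopy sphere that bounds a parallelizable manifold is Sasaki-Einstein \cite{BGK05,LST22}. So the question of \cite{BT14} leads to the following one.

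\begin{question}\label{ques}
Does every closed simply connected Sasakian manifold admit some Sasaki metric that is CSC, or at least extremal?
\end{question}

Our main result gives a negative answer.

\begin{theorem}\label{thmA}
There are infinitely many homotopy types of closed simply connected Sasakian 7-manifolds that admit no extremal Sasaki metric.
\end{theorem}

To prove this we must control all Sasakian structures on one smooth manifold. For a primitive ample class $t$ on a simply connected projective threefold $X$, let $M_t\to X$ be the Boothby-Wang circle bundle. It is a simply connected Sasakian 7-manifold.

\begin{theorem}\label{thmB}
There is a smooth simply connected projective threefold $X$, with a set $\cT$ of primitive ample classes whose rays are dense in the ample cone, such that the following holds for $t\in\cT$. Every Sasakian structure on a closed manifold homotopy equivalent to $M_t$ is regular and has a 1-dimensional Sasaki cone. Its quotient $Y$ is a minimal threefold of general type, in a bounded family independent of $t$. Moreover, there is an isomorphism $H^2(X,\Z)\to H^2(Y,\Z)$ that preserves cubic forms and takes $t$ to the Euler class.
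\end{theorem}

The rigidity is fine enough to detect the smooth structure.

\begin{theorem}\label{thmC}
The manifolds $M$ of Theorem \ref{thmA} can be chosen so that, for every exotic 7-sphere $\Sigma$, the manifold $M\#\Sigma$ admits no Sasakian structure. There are also infinitely many closed simply connected CSC Sasaki 7-manifolds with this property.
\end{theorem}

\begin{remark}
Here $M\#\Sigma$ is homeomorphic to $M$, and $\Sigma$ itself is Sasaki-Einstein \cite{BGK05}. Seven is the lowest dimension for such simply connected examples, since homeomorphic closed simply connected 5-manifolds are diffeomorphic \cite{Bar65}. Our arguments use the birational geometry of threefolds, and we make no claim about Question \ref{ques} in other dimensions.
\end{remark}

The homotopy invariant that we use is the Bianchi-Massey tensor of Crowley and Nordstr\"om \cite{CN20}. For Sasakian 7-manifolds it appears, as the obstruction to formality, in the work of Mu\~noz and Tralle \cite{MT15}. We show that generically it determines the cubic form of the quotient. This is an analogue of the rigidity of the Gauss equations \cite{BBG83}. The idea that rigid cubic forms restrict group actions is due to Puppe \cite{Pup95}, who applied it to 6-manifolds, and our degree argument is in the spirit of \cite{BH82}. Bounds for threefolds in terms of their topology were studied by Cascini and Tasin \cite{CT18}. That a badly singular contraction destabilizes nearby polarizations is an idea of Panov and Ross \cite{PR09} and of Odaka \cite{Oda13}.

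The paper is organized as follows. Section \ref{cubic} contains the linear algebra that recovers a cubic form from a curvature tensor. In Section \ref{bundles} we identify this tensor with a Massey product, and use integral Massey products to show that the Reeb action is free. In Section \ref{threefold} we find $X$ among complete intersections in a ruled manifold, using a sieve to impose a condition at every prime. Section \ref{family} bounds the possible quotients and proves Theorem \ref{thmB}. In Section \ref{extremal} we destabilize all of these quotients at once, and prove Theorems \ref{thmA} and \ref{thmC}.

\section{Cubic Forms and Their Curvature}\label{cubic}

\subsection{Polars and Base Points}
Let $\Lambda$ be a lattice or a finite dimensional vector space, with symmetric algebra $S^*\Lambda$. A {\it cubic form} is a linear functional $F$ on $S^3\Lambda$. The {\it polar} of $y\in\Lambda$ is the bilinear form $F_y(x,z)=F(xyz)$, and we call $y$ {\it nondegenerate} if $F_y$ is. Put
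$$I=\{q\in S^2\Lambda\mid F(qy)=0\text{ for all }y\in\Lambda\},$$
and let $I^2\subset S^4\Lambda$ be the span of the products of two elements of $I$. Over a field, a {\it base point} is a nonzero linear form $\chi$ on $\Lambda$, with values in the algebraic closure, such that $q(\chi)=0$ for all $q\in I$. Since $I$ is the annihilator of the space of polars, there is a base point exactly when some polar has rank one over the algebraic closure.

Work over a field and let $t$ be nondegenerate. Write $\<x,y\>=F(txy)$, and define a commutative product with unit $t$ by $\<x\circ y,z\>=F(xyz)$. The elements $q_{xy}=xy-t(x\circ y)$ span $I$. The {\it curvature} of the pair $(F,t)$ is
\begin{equation}\label{R}
R(y,z,u,v)=\<y\circ u,z\circ v\>-\<y\circ v,z\circ u\>=\<a(y,z,u),v\>,
\end{equation}
where $a(y,z,u)=z\circ(y\circ u)-y\circ(z\circ u)$ is the associator. It vanishes when an argument equals $t$. So $a$ has values in $t^\perp$, and $R$ is a tensor on the quotient $V$ of $\Lambda$ by the line through $t$. Expanding the products gives
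\begin{equation}\label{syz}
q_{yu}q_{zv}-q_{yv}q_{zu}=t\kappa,\qquad \kappa\in S^3\Lambda,\qquad F(\kappa)=-R(y,z,u,v).
\end{equation}

\begin{lemma}\label{nonflat}
If $F$ has no base point, then $R\ne0$.
\end{lemma}

\begin{proof}
If $R=0$, then $(\Lambda,\circ)$ is a commutative associative algebra with unit. A homomorphism from it to the algebraic closure annihilates every $q_{xy}$.
\end{proof}

\subsection{Rigid Pairs}
Assume now that the characteristic is zero. For $0\neq u\in V$, let $\cS_u$ be the space of linear maps $\psi:V\to V/u$ satisfying
\begin{equation}\label{jac}
R(y,z,u,\psi x)+R(z,x,u,\psi y)+R(x,y,u,\psi z)=0.
\end{equation}
This space depends only on $R$ and $u$. Lift $u$ to $\Lambda$. From
$$R(y,z,u,v)=F((u\circ y)zv)-F(y(u\circ z)v)$$
we see that $\cS_u$ contains the projection $\iota$ and the map $\tau_u:x\mapsto u\circ x$. In both cases the six terms of \eqref{jac} cancel in pairs.

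\begin{definition}
The pair $(F,t)$ is \emph{rigid} if, for some $u$, the space $\cS_u$ has dimension two and every nontrivial linear combination of $\iota$ and $\tau_u$, over the algebraic closure, has rank at least two.
\end{definition}

This is a Zariski open condition on $(F,t,u)$. In particular, for a rigid pair it holds for general $u$.

\begin{lemma}\label{example}
Let $H,E$ be independent vectors in $\C^{13}$. There is a cubic form $F$ that vanishes on the multiples of $HE$ and for which $(F,H-E)$ is rigid.
\end{lemma}

\begin{proof}
Complete $u=-E$ and $H$ to a basis by vectors $e_i$, $i\in\Z/11$. Choose distinct numbers $\lambda_i$ and set
$$F(u^3)=F(H^3)=F(e_{i-1}e_ie_{i+1})=1,\quad F(ue_i^2)=\lambda_i,\quad F(He_i^2)=1-\lambda_i,$$
with $F=0$ on all other monomials. For $t=H+u$ the basis is orthonormal, $u\circ e_i=\lambda_ie_i$, and
$$R(e_i,e_j,u,v)=(\lambda_i-\lambda_j)F(e_ie_jv).$$
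The $e_i$ form a basis of $V/u$. Let $\psi\in\cS_u$ and write $\psi e_k=\sum_j\psi_{j,k}e_j$. We apply \eqref{jac} to triples of the $e_i$, labelled by their indices.

The triple $(j-1,j+1,k)$ gives $\psi_{j,k}=0$ for $j-k\in\{4,5,6,7\}$. The triples $(k,k+3,k+4)$ and $(k,k+4,k+5)$, and their reflections about $k$, then give $\psi_{k\pm2,k}=\psi_{k\pm3,k}=0$. Next, $(k,k+2,k+3)$ and its reflection give $\psi_{k\pm1,k}=0$. The triples $(k-1,k,k+1)$ now say that any three consecutive points $(\lambda_k,\psi_{k,k})$ are collinear. So after subtracting a combination of $\iota$ and $\tau_u$ we have $\psi e_k=0$ for all $k$. The triples $(u,e_{j-1},e_{j+1})$ then give $\psi u=0$. Finally, a nontrivial combination of $\iota$ and $\tau_u$ has rank at least ten.
\end{proof}

\subsection{Recovering the Cubic Form}

\begin{proposition}\label{torelli}
Let $(\Lambda,F,t)$ and $(\Lambda',F',t')$ be defined over $\Q$, with $t,t'$ nondegenerate and $F(t^3),F'(t'^3)>0$. Suppose that $(F,t)$ is rigid, and that $R'=\varepsilon R$ under an identification $V'=V$, where $\varepsilon=\pm1$. Then $\varepsilon=1$, and there are $\sigma\in\Q^*$ and an isomorphism $\phi:\Lambda\to\Lambda'$, inducing the identity of $V$, with
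$$\phi(t)=\sigma t',\qquad \phi^*F'=\sigma^{-1}F.$$
\end{proposition}

\begin{proof}
We first note the following consequence of rigidity.
\begin{itemize}
\item[$(*)$] If $v\in V$ and $0\ne\lambda\in V^*$ satisfy $\lambda\wedge R(\cdot,\cdot,u,v)=0$ for all $u$, then $v=0$.
\end{itemize}
Indeed, $\lambda\otimes v$ lies in $\cS_u$ and has rank at most one, so $v\in\Q u$ for general $u$.

Choose splittings $V\to\Lambda$ and $V\to\Lambda'$. The two products induce symmetric bilinear maps $T,T':V\times V\to V$. Since $\tau'_u\in\cS_u$, for general $u$ there is a number $\sigma(u)$ such that
$$T'(u,v)\equiv\sigma(u)T(u,v)\mod \Q u+\Q v\qquad\text{for all }v.$$
As $\tau_u$ is not a multiple of $\iota$, we have $T(u,v)\notin\Q u+\Q v$ for general $v$. By symmetry, $\sigma(u)$ equals a constant $\sigma$ for general $u$. Thus $N=T'-\sigma T$ satisfies $N(u,v)\wedge u\wedge v=0$ identically. Replacing $v$ by $u+v$ gives $N(u,u)\wedge u=0$, so $N(u,v)=\ell(u)v+\ell(v)u$ for a linear form $\ell$. Subtracting $\ell\otimes t'$ from the second splitting makes $N=0$.

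Let $\phi$ match the two splittings and take $t$ to $\sigma t'$. Then
$$\phi x\circ'\phi y=\sigma\phi(x\circ y)+\beta(x,y)t'$$
for a bilinear form $\beta$ on $V$. Therefore, in $V$,
$$a'(y,z,u)=\sigma^2a(y,z,u)+\beta(y,u)z-\beta(z,u)y.$$
Let $0\neq\lambda\in V^*$. Let $v,v'\in V$ be the vectors dual to $\lambda$ for the nondegenerate forms on $t^\perp\cong V$ and on $t'^\perp\cong V$. Applying $\lambda$ and using \eqref{R}, we obtain
$$R(\cdot,\cdot,u,\varepsilon v'-\sigma^2v)=\beta(\cdot,u)\wedge\lambda.$$
By $(*)$ we have $\varepsilon v'=\sigma^2v$. Hence $\sigma\ne0$, and $\beta=0$ because $\lambda$ was arbitrary.

The associators span $t^\perp$, again by $(*)$, so $\phi(t^\perp)=t'^\perp$. Since $F(xyz)=\<(x\circ y)\circ z,t\>$, it follows that $\phi^*F'=dF$ for some $d\in\Q$. Then $R'=d\sigma R$, so $d\sigma=\varepsilon$. Lastly, $F'(t'^3)=d\sigma^{-3}F(t^3)$ shows that $d\sigma>0$.
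\end{proof}

\section{Sasakian Geometry on Circle Bundles over Threefolds}\label{bundles}

Let $M$ be a closed simply connected quasi-regular Sasakian 7-manifold. We refer to \cite{BG08} for the following facts. The Reeb field generates an effective circle action whose quotient is a projective orbifold. Let $\Lambda=H^2_{S^1}(M,\Z)$, and let $t\in\Lambda$ be the Euler class, with the sign that makes it ample. By the Gysin sequence, $\Lambda$ is a lattice and $\Lambda/\Z t=H^2(M,\Z)$. Scale the contact form $\eta$ so that $d\eta$ represents $t$ in basic cohomology, and orient $M$ by $\eta\wedge(d\eta)^3$. The cup product of the orbifold,
$$F(xyz)=\int_M\eta\wedge x\wedge y\wedge z,$$
is a rational cubic form on $\Lambda$. We have $F(t^3)>0$, and $t$ is nondegenerate by the hard Lefschetz theorem. Passing to the conjugate Sasakian structure changes the signs of $t$ and $F$, and preserves the metric and the orientation.

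\subsection{A Massey Product}
Let $N$ be a space, $\Gamma$ a lattice, and $\Gamma\to H^2(N,\Z)$ a homomorphism. It is induced by a map from $N$ to $B=K(\Gamma^*,2)$, which we regard as an inclusion, and $H^*(B,\Z)=S^*\Gamma$. Suppose that $q_i,r_i\in S^2\Gamma$ vanish in $H^4(N,\Z)$ and that $\sum q_ir_i=0$ in $S^4\Gamma$. Lift $q_i$ to $\tilde q_i\in H^4(B,N)$. Then $\sum\tilde q_ir_i$ is the coboundary of a unique class
$$\mm\in H^7(N,\Z).$$
Since the $r_i$ vanish on $N$, this class does not depend on the lifts. It is therefore natural in $N$. The same definition applies with rational coefficients.

\begin{lemma}\label{massey}
Let $M$ be as above, and suppose that $\sum q_ir_i=t\kappa$ with $q_i,r_i\in I\otimes\Q$. The images $\bar q_i,\bar r_i$ in $S^2H^2(M,\Q)$ define a class $\mm$ with $\mm[M]=\pm F(\kappa)$, where the sign depends only on conventions.
\end{lemma}

\begin{proof}
Split $\Lambda\to\Lambda/\Z t$, and write $q_i=\bar q_i+tl_i$ and $r_i=\bar r_i+tk_i$. Then $\kappa=\sum(l_i\bar r_i+q_ik_i)$. Represent a basis of $\Lambda$ containing $t$ by closed basic forms, using $d\eta$ for $t$. As forms, $q_i=d\gamma_i$ with $\gamma_i$ basic, so $\bar q_i=d(\gamma_i-\eta\wedge l_i)$. Up to sign, $\mm$ is represented by $\sum(\gamma_i-\eta\wedge l_i)\wedge\bar r_i$. Basic 7-forms vanish, so the integral of this form is $-\sum F(l_i\bar r_i)=-F(\kappa)$.
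\end{proof}

Together with \eqref{syz}, this shows that the curvature $R$ on $V=H^2(M,\Q)$ is an invariant of the oriented homotopy type of $M$; compare \cite{MT15,CN20}.

\subsection{The Regularity Theorem}

\begin{theorem}\label{regular}
Let $X$ be a smooth simply connected projective threefold with torsion free cohomology. Let $F$ be the cup form on $\Lambda=H^2(X,\Z)$, and let $t$ be primitive and ample. Assume that $(F,t)$ is rigid and that, for every prime $p$,
\begin{enumerate}
\item[(i)] the quadrics in $I$ have no nontrivial common zero in ${\rm Hom}(\Lambda,\FF_p)$;
\item[(ii)] there is $\kappa\in S^3\Lambda$ with $t\kappa\in I^2$ and $p\nmid F(\kappa)$.
\end{enumerate}
Let $M'$ be a closed quasi-regular Sasakian manifold and $f:M'\to M_t$ a homotopy equivalence. Then $M'$ is regular and $f$ has degree $+1$. After conjugating $M'$ if necessary, there is an isomorphism $\phi:(\Lambda,F,t)\to(\Lambda',F',t')$ that induces $f^*$ on $H^2$.
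\end{theorem}

\begin{proof}
Proposition \ref{torelli} gives $\deg f=1$ and a rational isomorphism $\phi$ inducing $f^*$, with $\phi(t)=\sigma t'$ and $\phi^*F'=\sigma^{-1}F$.

We first show that $\phi(\Lambda)\subset\Lambda'$. Choose an isomorphism of lattices $\phi_0:\Lambda\to\Lambda'$ that induces $f^*$ and takes $t$ to $t'$. For $q\in I$, the class $\phi_0(q)$ vanishes in $H^4(M',\Z)$. By the Gysin sequence there is $\theta\in\Lambda'$ such that the quadric $q'=\phi_0(q)-t'\theta\in S^2\Lambda'$ vanishes in $H^4_{S^1}(M',\Z)$. The rational quadric $q'-\phi(q)$ is divisible by $t'$ and lies in $I'\otimes\Q$. As $t'$ is nondegenerate, this quadric is zero. Thus
\begin{equation}\label{intrel}
\phi(q)\in S^2\Lambda',\quad\text{and}\quad\phi(q)=0\ \text{ in }H^4_{S^1}(M',\Z),\qquad\text{for all }q\in I.
\end{equation}
Choose $\chi_0:\Lambda'\to\Z$ with $\chi_0(t')=1$, and put $\chi=\chi_0\phi$. By \eqref{intrel}, $q(\chi)\in\Z$ for all $q\in I$. If $\chi$ had least denominator $n>1$, then $n\chi$ would contradict (i) at a prime dividing $n$. So $\chi$ is integral. Since $\phi-\phi_0$ has values in $\Q t'$, the map $\phi$ is integral too. In particular $\sigma\in\Z$.

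Now let $C\subset S^1$ have prime order $p$, and let $N=M'\times_CEC$. The map $\phi$ induces $\rho:\Lambda\to H^2(N,\Z)$, and $\rho$ kills $I$ by \eqref{intrel}. Let $Z$ be a component of the fixed set $M'^C$. On $Z\times BC$ we have
$$\rho(x)=\rho_Z(x)+\chi_Z(x)t',$$
where $\rho_Z(x)\in H^2(Z,\Z)$, $\chi_Z(x)\in\FF_p$, and $t'$ generates $H^2(BC,\Z)$. Restricting to $BC$ shows that $q(\chi_Z)=0$ for all $q\in I$. Hence $\chi_Z=0$ by (i). As $\chi_Z(t)=\sigma$, the group $C$ can have fixed points only if $p$ divides $\sigma$. It therefore suffices to prove that $\sigma=\pm1$.

Suppose that $p$ divides $\sigma$, so that $\rho(t)=0$. Write $t\kappa=\sum q_ir_i$ as in (ii), with $q_i,r_i\in I$. Taking $\Gamma=\Lambda/\Z t$, we obtain a class $\mm\in H^7(N,\Z)$. By naturality and Lemma \ref{massey} applied to $M_t$, its restriction to $M'$ has value $\pm F(\kappa)$ on $[M']$. This number is prime to $p$.

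On the other hand, $\chi_Z=0$ means that the restriction of $\rho$ to $Z\times BC$ is pulled back from $Z$. The same is then true of $\mm$. The action is effective, so $\dim Z<7$ and this restriction of $\mm$ vanishes. Thus $\mm$ comes from
$$H^7_C(M',M'^C;\Z)=H^7_c\bigl((M'\setminus M'^C)/C;\Z\bigr).$$
Since $M'\setminus M'^C$ is a $p$-fold oriented cover of its quotient, the value of $\mm$ on $[M']$ is divisible by $p$. This is a contradiction.
\end{proof}

\section{The Construction of the Threefold}\label{threefold}

\subsection{Complete Intersections in a Ruled Manifold}
Let $m=1000$ and $W_0=(\PP^m)^{12}$, with hyperplane classes $x_1,\ldots,x_{12}$. Put
$$L=x_1+2(x_2+\cdots+x_{12}),\qquad W=\PP(\cO\oplus L)\longrightarrow W_0.$$
Let $E$ and $H=E+L$ be the two disjoint sections. Then
$$H^*(W,\Z)=\Z[x_1,\ldots,x_{12},E]/(x_i^{m+1},HE).$$
From now on $\Lambda=H^2(W,\Z)$, a lattice of rank 13. The manifold $W$ is toric, its nef cone is spanned by $H$ and the $x_i$, and its ample classes are very ample. In particular $H-\epsilon E$ is ample for $0<\epsilon<1$.

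Let $r=\dim W-3=12m-2$. Any tuple $D=(D_1,\ldots,D_r)$ of classes, ample or not, defines a cubic form
$$F^D(xyz)=\int_Wxyz\,D_1\cdots D_r.$$
We call a cubic form over a field {\it good} if, over the algebraic closure, it has no base point and some vector in the span of $H$ and $E$ is nondegenerate. A form fails to be good exactly when $\det F_{aH+cE}$ vanishes identically or some $y\neq0$ has a polar of rank at most one. So the tuples $D$ for which $F^D$ is not good form a closed subset $\mathcal Z$ of the affine space ${\mathbb A}^{13r}_\Z$.

For $j=3,4$ let $\cC_j$ be the dual of $H^{2j}(W,\C)$. It is the space of complex functionals on $S^j\Lambda$ that vanish on the multiples of $HE$.

\begin{lemma}\label{codim}
Over $\C$, the map $D\mapsto F^D\in\cC_3$ is dominant, and $\mathcal Z$ has codimension at least two.
\end{lemma}

\begin{proof}
By Poincar\'e duality, the product $D_1\cdots D_{r-1}$ is an element $\Phi$ of $\cC_4$. Take an ample class $A$ and a basis $\ell_1^4,\ldots,\ell_n^4$ of $H^8(W,\C)$. Here $n\le\binom{16}{4}$, so $4n\le r-1$. The classes
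$$A^{r-1-4n}\prod_{i=1}^n(A^4-s_i\ell_i^4),\qquad s\in\C^n,$$
are products of $r-1$ linear factors. Their derivatives at $s=0$ are $-A^{r-5}\ell_i^4$, and these span $\cC_4$ by the hard Lefschetz theorem. So $(D_1,\ldots,D_{r-1})\mapsto\Phi$ is dominant. If $y\notin\C H\cup\C E$, then $y$ is not a zero divisor modulo $HE$, and the linear map $\cC_4\to\cC_3$, $\Phi\mapsto\Phi(y\,\cdot)$, is onto. This proves the first claim.

Next, the forms that are not good have codimension at least two in $\cC_3$. Indeed, the coefficients of $a^{12}c$ and $ac^{12}$ in $\det F_{aH+cE}$ are, up to nonzero constants,
$$F(E^3)\det(F_H|_{\Lambda/E})\qquad\text{and}\qquad F(H^3)\det(F_E|_{\Lambda/H}).$$
The two matrices are generic symmetric matrices in disjoint sets of variables, so these polynomials are coprime. Moreover, let $U$ be a complement of the span of $H$ and $E$. For fixed $y\ne0$, the map $F\mapsto F_y|_U$ takes $\cC_3$ onto the symmetric forms on $U$, among which those of rank at most two have codimension 45. Hence
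\begin{equation}\label{rank2}
{\rm codim}\,\{F\in\cC_3\mid {\rm rank}\,F_y\le2\text{ for some }y\neq0\}\geq 45-12.
\end{equation}

It follows that the pairs $(\Phi,y)$ for which $\Phi(y\,\cdot)$ is not good have codimension at least two. So for general $D_1,\ldots,D_{r-1}$, the $D_r$ with $D\in\mathcal Z$ have codimension at least two. Thus the equation of a hypersurface contained in $\mathcal Z$ cannot involve $D_r$. By symmetry it cannot involve any $D_j$, so there is no such hypersurface.
\end{proof}

\subsection{The Conditions at Each Prime}
Put $w=x_3+\cdots+x_{12}$.

\begin{lemma}\label{local}
For every prime $p$ there is $D\in\Lambda^r$ such that, modulo $p$, the form $F=F^D$ has no base point and $H+E$ is nondegenerate. For $p=2$ we may also require that $c_1(W)-\sum D_j\equiv w$ mod $2$, and that $F(y^3)\equiv2$ mod $4$ for all $y\equiv w$ mod $2$.
\end{lemma}

\begin{proof}
Let $p$ be odd. Take $m-2$ copies of $x_1$ and, for each $i\geq2$, take $m-1$ copies of $x_i$ and one copy of $x_i+c_ix_1$, where $c_i=\pm1$. On $H^2(W_0)$ the form $F$ vanishes. The form $Q=F_E$ on $H^2(W_0)$ is diagonal in the basis $x_1$, $e_i=c_ix_1-x_i$, with entries $1,-1,\ldots,-1$. Thus
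$$Q(L,L)=\Bigl(1+2\sum c_i\Bigr)^2-44.$$
We can make this number $-35$ or $-43$, so we can make it prime to $p$. Since $(H+E)^2=L^2$, the polar of $H+E$ in the basis $x_1,\ldots,x_{12},H+E$ is $2Q\oplus 2Q(L,L)$, which is nondegenerate modulo $p$. The quadrics $x_i^2$ ($i\geq2$), $e_2e_3$ and $HE$ lie in $I$ and have no nontrivial common zero.

Let $p=2$, and write $h=x_1$. Take $m-3$ copies of $h$, $m-1$ copies of each $x_i$ with $i\ge2$, and the twelve classes
$$e_i=h+x_i\quad(2\le i\le11),\qquad e_{12}=H+x_{12},\qquad E+x_2.$$
As $c_1(W)=(m+1)\sum x_i+H+E$, we have $c_1(W)-\sum D_j\equiv w$ mod 2. Put $e_0=H+x_2$. To compute $F$ modulo 2 we multiply by these twelve classes in the ring
$$\FF_2[h,x_2,\ldots,x_{12},E]/(h^4,x_i^2,HE),\qquad H+E=h,$$
whose top class is $h^3x_2\cdots x_{12}E$. In this ring
$$e_i^2=h^2\quad(2\le i\le 11),\qquad e_{12}^2=hH,\qquad e_0(E+x_2)=hx_2.$$
These identities show that the matrix of $F_h$ in the basis $h,e_0,e_2,\ldots,e_{12}$ is the identity modulo 2. They also show that $x_i^2$ ($i\geq2$), $e_2e_3$ and $HE$ are again relations, so there is no base point.

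Since $w^2\equiv\sum_{i\geq3}x_i^2$, the number $F(w^2z)$ is even for all $z$. Hence $F(w^3)$ is even, and $F((w+2z)^3)\equiv F(w^3)$ mod 4. If this residue is zero, replace one of the copies of $x_3$ in $D$ by $x_3+2h$. Nothing changes modulo 2, while $F(w^3)$ changes by $2F(hwx_3)$ modulo 4. Finally $F(hwx_3)$ is odd, because $w\equiv e_0+e_2+\cdots+e_{12}$ and $x_3\equiv h+e_3$.
\end{proof}

\subsection{The Choice of $X$}
We use two known results. The first is Ekedahl's sieve \cite{Eke91}; see also \cite[Theorem 3.3]{Bha14}. Let $\mathcal Z$ be a closed subset of an affine space over $\Z$, of codimension at least two over $\C$, whose complement has an $\FF_p$-point for every $p$. Fix a residue class modulo $n$ that avoids $\mathcal Z$ modulo the primes dividing $n$. Then the integer points in this class that avoid $\mathcal Z$ modulo every prime have positive density in any nonempty open polyhedral cone.

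The second is a theorem of Szafarczyk \cite{Sza22}: for a general complex cubic form in $n\geq8$ variables, $I^2$ has codimension $n$ in the space of quartics.

In what follows, a product of three classes also denotes its value under $F$.

\begin{proposition}\label{X}
There is a smooth simply connected threefold $X\subset W$ with torsion free cohomology, $H^2(X,\Z)=\Lambda$ and $K_X$ ample, whose cubic form $F$ has the following properties.
\begin{enumerate}
\item Over $\C$ the cubic $F$ is smooth, the polar of every nonzero vector has rank at least three, $I^2$ has codimension 13, and $(F,H-E)$ is rigid.
\item Modulo each prime, $F$ has no base point and some vector in $\Z H+\Z E$ is nondegenerate.
\item If $y\equiv K_X$ mod $2$, then $y^3\equiv2$ mod $4$.
\item $H^3>0$, $E^3>0$, $\ker F_H=\Q E$, and $p_1(X)E<-72E^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every smooth cubic is equivalent to one in $\cC_3$: take a nonzero vector with degenerate polar and a nonzero vector in the kernel of that polar. These are independent by smoothness. Hence Szafarczyk's theorem, \eqref{rank2} and Lemma \ref{example} show that (1) holds on a dense open subset of $\cC_3$. By Lemma \ref{codim} it holds for all $D$ outside a set of density zero.

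Apply the sieve in the cone of ample tuples, prescribing $D$ modulo $4,3,5,7,11$ as in Lemma \ref{local}. We obtain an ample tuple that satisfies (1) and is good modulo every prime. We may assume that $D_1-nL$ is ample for a given large $n$, since this also excludes only a set of density zero. Let $X$ be a smooth complete intersection of type $D$. Its topological properties follow from the Lefschetz theorem and Poincar\'e duality. By adjunction, $K_X$ is ample for large $n$ and $K_X\equiv w$ mod 2, which gives (3). Property (2) was imposed for $p\leq11$. It holds for $p\geq13$ because a nonzero binary form of degree 13 cannot vanish on all of $\PP^1(\FF_p)$.

For general $X$, the surfaces $X\cap H$ and $S=X\cap E$ are smooth ample complete intersections in $W_0$. The numbers $H^3$ and $E^3$ are their degrees with respect to $L$. By the Lefschetz and Hodge index theorems, $F_H$ is nondegenerate on $H^2(W_0,\Q)$, so its kernel is $\Q E$. Finally,
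$$p_1(X)=(m+1)\sum x_i^2+H^2+E^2-\sum D_j^2.$$
On $S$ we have $H=0$, $E=-L$, $x_i^2\le L^2$, $D_j^2>0$ and $D_1^2\geq n^2L^2$. So $p_1(X)E\le(12m+13-n^2)E^3$, which gives (4).
\end{proof}

\subsection{The Polarizations}
We fix this $X$ for the rest of the paper. By Proposition \ref{X}(2), the map $S^2\Lambda\to H^4(X,\Z)=\Lambda^*$ is onto. Therefore $I$ surjects onto the space of relations of $F$ modulo $p$, and condition (i) of Theorem \ref{regular} holds.

\begin{lemma}\label{n0}
There is an integer $n_0\geq1$ such that every primitive $t\in\Lambda$ that is nondegenerate modulo the primes dividing $n_0$ satisfies condition {\rm (ii)} of Theorem \ref{regular} at all primes.
\end{lemma}

\begin{proof}
It suffices to find $\kappa$ with coefficients in the local ring $\Z_{(p)}$. If $t$ is nondegenerate modulo $p$, we use \eqref{syz} and Lemma \ref{nonflat}.

For the other primes, extend each $\lambda\in\Lambda^*$ to a derivation $\partial_\lambda$ of $S^*\Lambda$. Define $\partial:S^4\Lambda\to\Lambda$ by $\lambda(\partial g)=F(\partial_\lambda g)$. This map kills $I^2$, and it has rank 13 since $\partial(y^4)=4F(y^3)y$. By Proposition \ref{X}(1), $I^2$ has finite index in $\ker\partial$. Let $n_0$ be divisible by this index, by 6, and by the primes at which the cubic is singular.

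Suppose that $p\nmid n_0$. We claim that the map $\kappa\mapsto(F(\kappa),\partial(t\kappa))\in\Z\oplus\Lambda$ is onto modulo $p$. If $(c,\lambda)$ annihilates its image, then taking $\kappa=y^3$ over $\overline{\FF}_p$ gives
$$(c+\lambda(t))F(y^3)+3\lambda(y)F(ty^2)=0.$$
Smoothness implies that the polynomial $F(y^3)$ is irreducible and that $F(ty^2)$ is not identically zero. Thus $\lambda=0$ and $c=0$, as claimed. So over $\Z_{(p)}$ there is $\kappa$ with $F(\kappa)=1$ and $t\kappa\in\ker\partial=I^2$.
\end{proof}

\begin{definition}
Let $\cT$ be the set of primitive ample classes $t$ on $X$ such that $(F,t)$ is rigid and $t$ is nondegenerate modulo the primes dividing $n_0$.
\end{definition}

Theorem \ref{regular} applies to every $t\in\cT$. By parts (1) and (2) of Proposition \ref{X}, the congruence conditions and the Zariski open condition can both be met in the plane spanned by $H$ and $E$. So $\cT$ contains arbitrarily long vectors in every open subcone of the ample cone, and also in every open subcone of the ample part of this plane.

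\section{The Family of Possible Quotients}\label{family}

\subsection{Boundedness}
A {\it marked threefold} will be a smooth simply connected projective threefold $Y$ with $b_3(Y)=b_3(X)$, together with an identification $H^2(Y,\Z)=\Lambda$ under which its cubic form is $F$. We regard $p_1(Y)$ as an element of $\Lambda^*$.

\begin{proposition}\label{bounded}
Every marked threefold has $h^{2,0}=0$ and is minimal of general type. All marked threefolds occur as fibers of one smooth projective family of marked threefolds over a base of finite type.
\end{proposition}

\begin{proof}
The Hodge structure gives a circle action on $H^2(Y,{\mathbb R})$ that preserves $F$. A smooth cubic form has finitely many linear automorphisms, so this action is trivial and $h^{2,0}(Y)=0$. Thus every class in $\Lambda$ is algebraic.

Suppose that $K_Y$ is not nef. By Mori's theorem \cite{Mor82} there is a contraction $Y\to Z$ of relative Picard number one that is either divisorial or has $\dim Z\le2$. The classes pulled back from $Z$ form a hyperplane. In the first case, the polar of the exceptional divisor vanishes on this hyperplane and so has rank at most two. In the second case, $F$ vanishes on the hyperplane. Both contradict Proposition \ref{X}(1).

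Wu's formula gives $K_Yxy\equiv x^2y+xy^2\equiv K_Xxy$ mod 2 for all $x,y\in\Lambda$. By Proposition \ref{X}(2) it follows that
\begin{equation}\label{w2}
K_Y\equiv K_X\mod 2.
\end{equation}
So $K_Y^3\ne0$ by Proposition \ref{X}(3), and the nef class $K_Y$ is big. Miyaoka's inequality \cite{Miy87} for minimal threefolds and the Riemann-Roch theorem give
$$K_Y^3\le3K_Yc_2(Y)=-72\chi(\cO_Y)\le36\,b_3(X).$$
Minimal models of general type with fixed dimension and bounded volume form a bounded family, by a theorem of Martinelli, Schreieder and Tasin \cite{MST20}. We keep the smooth fibers that admit a marking. Since the group of automorphisms of $(\Lambda,F)$ is finite, their markings form a finite \'etale cover of the base.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take any Sasakian structure on a closed manifold homotopy equivalent to $M_t$, and a maximal torus $T$ in its automorphism group. The Sasaki cone contains a quasi-regular Reeb field. By Theorem \ref{regular} this field is regular. Its quotient $Y$ has $b_3(Y)=b_3(M_t)=b_3(X)$ by the Gysin sequence, so $Y$ is a marked threefold with Euler class $t$. (If conjugation was needed, mark the original quotient by $-\phi$.) The torus $T/S^1$ acts effectively and holomorphically on $Y$, which is of general type. So $T=S^1$, and the structure we started with was already regular. The remaining claims follow from Proposition \ref{bounded}.
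\end{proof}

\subsection{The Pontryagin Class}

\begin{proposition}\label{p1}
Let $\mathcal K\subset\Lambda\otimes{\mathbb R}$ be a closed cone whose nonzero elements are ample on $X$, and let $t\in\cT\cap\mathcal K$ be sufficiently long. Let $\Sigma$ be a homotopy 7-sphere, possibly standard. Then the quotient $Y$ of any Sasakian structure on $M_t\#\Sigma$, marked by applying Theorem \ref{regular} to the natural homeomorphism onto $M_t$, satisfies $p_1(Y)=p_1(X)$.
\end{proposition}

\begin{proof}
The homeomorphism is a diffeomorphism outside a point, so it preserves $p_1$. Represent $p_1(X)$ by $q\in S^2\Lambda$. The class $p_1(Y)-q$ on $Y$ then pulls back to zero on the circle bundle. Hence
$$p_1(Y)-p_1(X)=F_t(y,\cdot)\qquad\text{for some }y\in\Lambda.$$
By Proposition \ref{bounded}, the left side lies in a finite set independent of $t$. By the hard Lefschetz theorem and compactness, the right side has norm at least $c\|t\|\|y\|$, where $c>0$ depends only on $\mathcal K$. So $y=0$ when $t$ is long.
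\end{proof}

\section{Extremal Metrics and Smooth Structures}\label{extremal}

\subsection{A Destabilizing Divisor}
The divisor $X\cap E$ can be contracted to a point. We show that the cubic form and $p_1$ force a similar divisor to exist on other marked threefolds.

\begin{lemma}\label{divisor}
Let $Y$ be a marked threefold with $p_1(Y)=p_1(X)$ on which $H-\epsilon E$ is ample for all small $\epsilon>0$. Then $Y$ contains a prime divisor $G$ of class $kE$, with $k\geq1$, such that $(K_Y+G)G^2<0$.
\end{lemma}

\begin{proof}
The class $H$ is nef and big. Suppose that $H^2G>0$ for every prime divisor $G$. By Nakamaye's theorem \cite[Theorem 10.3.5]{Laz04}, the augmented base locus of $H$ is the union of the subvarieties on which $H$ has degree zero, so it contains no divisor. For small rational $\epsilon>0$, a multiple of $H+\epsilon E$ then defines a birational map and has no fixed component. By Bertini's theorem it is the class of an integral surface. On that surface $H^2>0$, $E^2>0$ and $HE=0$, contradicting the Hodge index theorem on a resolution.

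So there is a prime divisor $G$ with $H^2G=0$. On $G$, the nef class $H$ is orthogonal to the ample class $H-\epsilon E$, and is therefore numerically trivial. Hence $G\in\ker F_H$, that is, $G=kE$ with $k\in\Z$. The class $L=H-E$ is ample on $G$, of degree $d=L^2G=kE^3$. So $k\geq1$.

Write $K=K_Y$. Since $(K+G)G^2=-k(K+G)LG$, it remains to rule out $(K+G)LG\le0$. Assume this inequality. Choose $v=v_0H+\sum v_ix_i$, with all coefficients in $\{1,2\}$, such that $v\equiv K+G$ mod 2. On the surface $X\cap E$ the class $v$ is ample and $2L-v$ is nef. As $X$ and $Y$ have the same cubic form,
$$v^2G>0,\qquad 0<vLG\le2d.$$
Let $N$ be the line bundle on $Y$ of class $(K+G+v)/2$. The Riemann-Roch theorem on $Y$ and Proposition \ref{X}(4) give
$$\chi(G,N)=\frac{v^2G}{8}+\frac{G^3-p_1(Y)G}{24}>3d.$$
The bundle $\omega_G\otimes N^{-1}$ has negative $L$-degree, so $h^2(G,N)=0$. Thus $h^0(G,N)>3d$.

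On the other hand, $NLG\le d$. Pass to a resolution of $G$ on which the moving part $P$ of the linear system of $N|_G$ is free. There $PL\le d=L^2$. If the image of this system is a surface, then
$$h^0(G,N)\le P^2+2\le (PL)^2/L^2+2\le d+2,$$
by the degree bound for nondegenerate surfaces and the Hodge index theorem. If the image is a curve, then $h^0(G,N)\le PL+1\le d+1$. Either way we have a contradiction, since $d\geq1$.
\end{proof}

\subsection{Non-existence of Extremal Metrics}
Suppose that an ample rational class $P$ on a smooth threefold contains a CSC K\"ahler metric. It is then K-semistable \cite{Don05}, and so slope semistable \cite{RT06}. If $G$ is an effective divisor and $P-cG$ is ample for a rational $c>0$, slope semistability gives
\begin{equation}\label{slope}
P^3\int_0^c(K+G)(P-xG)^2\,dx-KP^2\int_0^c(P-xG)^3\,dx\ \geq\ 0.
\end{equation}

\begin{proposition}\label{unstable}
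There is $\epsilon_0\in(0,1)$ such that, for rational $0<\epsilon<\epsilon_0$, no marked threefold $Y$ with $p_1(Y)=p_1(X)$ has a CSC K\"ahler metric in the class $H-\epsilon E$.
\end{proposition}

\begin{proof}
Otherwise there are such metrics in classes $P_j=H-\epsilon_jE$, with $\epsilon_j$ decreasing to zero, on fibers $Y_{b_j}$ of the family in Proposition \ref{bounded}. Let $B$ be a minimal closed subset of the base containing $b_j$ for infinitely many $j$, and discard the other indices. Then $B$ is irreducible, and each nonempty Zariski open subset of $B$ contains $b_j$ for all large $j$. The classes $K$ and $p_1$ are constant along $B$.

Since $h^1(\cO)=h^2(\cO)=0$ on the fibers, each class in $\Lambda$ is represented by a line bundle \'etale locally on $B$. So its ampleness is a Zariski open condition, and its effectivity is a Zariski closed condition. On a very general fiber all the $P_j$ are ample, and Lemma \ref{divisor} applies. As $B$ is not a countable union of proper closed subsets, there is one integer $k\geq1$ such that $G=kE$ is effective on every fiber and $(K+G)G^2<0$.

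For $P=H$, the relation $HG=0$ reduces the left side of \eqref{slope} to
$$\frac{c^3}{3}\,H^3\cdot(K+G)G^2+\frac{c^4}{4}\,KH^2\cdot G^3.$$
Fix a rational $c>0$, with $kc<\epsilon_1/2$, for which this is negative. The left side of \eqref{slope} is then negative for $P=P_j$ and all large $j$. For large $j$, both $P_1$ and $P_j$ are ample on $Y_{b_j}$, and $P_j-cG$ lies on the segment between them. This contradicts \eqref{slope}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\mathcal K$ be the closed cone spanned by $H-\frac{\epsilon_0}{3}E$ and $H-\frac{\epsilon_0}{2}E$. Take $t\in\cT\cap\mathcal K$ long enough for Proposition \ref{p1}, and suppose that $M_t$ has an extremal Sasaki metric. By Theorem \ref{thmB} it is regular. Up to conjugation and scaling, it induces an extremal K\"ahler metric in the class $t$ on a marked threefold $Y$ with $p_1(Y)=p_1(X)$. Since $Y$ is of general type, it has no nonzero holomorphic vector fields, so this metric is CSC. This contradicts Proposition \ref{unstable}.

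The torsion subgroup of $H^4(M_t,\Z)$ has order $|\det F_t|$, which tends to infinity as $t$ does in $\mathcal K$. So we obtain infinitely many homotopy types.
\end{proof}

\subsection{Exotic Smooth Structures}
We use the Kreck-Stolz form of the Eells-Kuiper invariant \cite{KS91}. Let $Z$ be a compact oriented 8-manifold, and let $c\in H^2(Z,\Z)$ lift $w_2(Z)$. Suppose that $p_1$ and $c^2$ vanish rationally on $\partial Z$. Lifting them to relative classes defines
$$s(Z,c)=\frac{p_1^2-4\,{\rm sign}(Z)}{896}-\frac{c^2p_1}{192}+\frac{c^4}{384}.$$
This number is additive under gluing along the boundary and under boundary connected sum. For closed $Z$ it is the index of a spin$^c$ Dirac operator, and so an integer. Every homotopy 7-sphere $\Sigma$ bounds a parallelizable manifold $Z_\Sigma$ of signature $8j$, and $\Sigma$ is standard exactly when $s(Z_\Sigma,0)=-j/28$ is an integer.

\begin{proof}[Proof of Theorem \ref{thmC}]
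Let $t$ be as in Proposition \ref{p1}, and suppose that $M_t\#\Sigma$ is Sasakian. By Theorems \ref{thmB} and \ref{regular} it is, as an oriented manifold, the circle bundle of class $t$ over a marked threefold $Y$. We have $p_1(Y)=p_1(X)$. Let $\Delta_X$ and $\Delta_Y$ be the two disc bundles. By \eqref{w2}, the class $c=K_X+t\in\Lambda$ lifts $w_2$ on both. The number $s$ of a disc bundle depends only on $F$, $t$, $c$ and the class $p_1$ of the base. Hence $s(\Delta_X,c)=s(\Delta_Y,c)$.

Now form the closed manifold
$$Z=(\Delta_X\,\natural\,Z_\Sigma)\cup_{M_t\#\Sigma}(-\Delta_Y).$$
The two classes $c$ agree on the common boundary, because the marking induces the identity of $H^2(M_t,\Z)$. They glue to a lift of $w_2(Z)$, because $H^1(M_t,\Z/2)=0$. So $s(Z,c)=s(Z_\Sigma,0)$ is an integer, and $\Sigma$ is standard.

This applies to the manifolds in the proof of Theorem \ref{thmA}. For the second assertion, recall that $K_X$ is ample, so $X$ is K\"ahler-Einstein by the Aubin-Yau theorem. It has no nonzero holomorphic vector fields, so all classes near $K_X$ contain CSC metrics \cite{LS94}. Take for $\mathcal K$ a small closed cone with $K_X$ in its interior. The long vectors $t\in\cT\cap\mathcal K$ give infinitely many CSC Sasaki manifolds $M_t$ with the required property.
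\end{proof}

\begin{thebibliography}{GMSY07}

\bibitem[Bar65]{Bar65} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. \textbf{82} (1965).

\bibitem[BBG83]{BBG83} E. Berger, R. Bryant and P. Griffiths, \emph{The Gauss equations and rigidity of isometric embeddings}, Duke Math. J. \textbf{50} (1983).

\bibitem[Bha14]{Bha14} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem[BG08]{BG08} C. P. Boyer and K. Galicki, \emph{Sasakian Geometry}, Oxford University Press, 2008.

\bibitem[BGK05]{BGK05} C. P. Boyer, K. Galicki and J. Koll\'ar, \emph{Einstein metrics on spheres}, Ann. of Math. \textbf{162} (2005).

\bibitem[BGS08]{BGS08} C. P. Boyer, K. Galicki and S. R. Simanca, \emph{Canonical Sasakian metrics}, Comm. Math. Phys. \textbf{279} (2008).

\bibitem[BHLT23]{BHLT23} C. P. Boyer, H. Huang, E. Legendre and C. W. T{\o}nnesen-Friedman, \emph{Existence and non-existence of constant scalar curvature and extremal Sasaki metrics}, Math. Z. \textbf{304} (2023).

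\bibitem[BT14]{BT14} C. P. Boyer and C. W. T{\o}nnesen-Friedman, \emph{Extremal Sasakian geometry on $S^3$-bundles over Riemann surfaces}, Int. Math. Res. Not. (2014).

\bibitem[BvC18]{BvC18} C. P. Boyer and C. van Coevering, \emph{Relative K-stability and extremal Sasaki metrics}, Math. Res. Lett. \textbf{25} (2018).

\bibitem[BH82]{BH82} W. Browder and W.-C. Hsiang, \emph{$G$-actions and the fundamental group}, Invent. Math. \textbf{65} (1982).

\bibitem[Cal82]{Cal82} E. Calabi, \emph{Extremal K\"ahler metrics}, Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, 1982.

\bibitem[CT18]{CT18} P. Cascini and L. Tasin, \emph{On the Chern numbers of a smooth threefold}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[CS18]{CS18} T. C. Collins and G. Sz\'ekelyhidi, \emph{K-semistability for irregular Sasakian manifolds}, J. Differential Geom. \textbf{109} (2018).

\bibitem[CN20]{CN20} D. Crowley and J. Nordstr\"om, \emph{The rational homotopy type of $(n-1)$-connected manifolds of dimension up to $5n-3$}, J. Topol. \textbf{13} (2020).

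\bibitem[Don05]{Don05} S. K. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. \textbf{70} (2005).

\bibitem[Eke91]{Eke91} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991).

\bibitem[FOW09]{FOW09} A. Futaki, H. Ono and G. Wang, \emph{Transverse K\"ahler geometry of Sasaki manifolds and toric Sasaki-Einstein manifolds}, J. Differential Geom. \textbf{83} (2009).

\bibitem[GMSY07]{GMSY07} J. P. Gauntlett, D. Martelli, J. Sparks and S.-T. Yau, \emph{Obstructions to the existence of Sasaki-Einstein metrics}, Comm. Math. Phys. \textbf{273} (2007).

\bibitem[JP26]{JP26} S. Jubert and C.-M. Pan, \emph{Extremal Sasaki manifolds and weighted K-stability}, arXiv:2610.10216.

\bibitem[KS91]{KS91} M. Kreck and S. Stolz, \emph{Some nondiffeomorphic homeomorphic homogeneous 7-manifolds with positive sectional curvature}, J. Differential Geom. \textbf{33} (1991).

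\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem[LS94]{LS94} C. LeBrun and S. R. Simanca, \emph{Extremal K\"ahler metrics and complex deformation theory}, Geom. Funct. Anal. \textbf{4} (1994).

\bibitem[LST22]{LST22} Y. Liu, T. Sano and L. Tasin, \emph{Infinitely many families of Sasaki-Einstein metrics on spheres}, arXiv:2203.08468.

\bibitem[MST20]{MST20} D. Martinelli, S. Schreieder and L. Tasin, \emph{On the number and boundedness of log minimal models of general type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020); arXiv:1610.08932.

\bibitem[Miy87]{Miy87} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, Adv. Stud. Pure Math. \textbf{10}, 1987.

\bibitem[Mor82]{Mor82} S. Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. \textbf{116} (1982).

\bibitem[MT15]{MT15} V. Mu\~noz and A. Tralle, \emph{Simply connected K-contact and Sasakian manifolds of dimension 7}, Math. Z. \textbf{281} (2015); arXiv:1408.2496.

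\bibitem[Oda13]{Oda13} Y. Odaka, \emph{The GIT stability of polarized varieties via discrepancy}, Ann. of Math. \textbf{177} (2013).

\bibitem[PR09]{PR09} D. Panov and J. Ross, \emph{Slope stability and exceptional divisors of high genus}, Math. Ann. \textbf{343} (2009).

\bibitem[Pup95]{Pup95} V. Puppe, \emph{Simply connected 6-dimensional manifolds with little symmetry and algebras with small tangent space}, Prospects in Topology, Ann. of Math. Stud. \textbf{138}, 1995.

\bibitem[RT06]{RT06} J. Ross and R. Thomas, \emph{An obstruction to the existence of constant scalar curvature K\"ahler metrics}, J. Differential Geom. \textbf{72} (2006).

\bibitem[Sza22]{Sza22} R. Szafarczyk, \emph{New elementary components of the Gorenstein locus of the Hilbert scheme of points}, arXiv:2206.03732.

\end{thebibliography}

\end{document}
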